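\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pc}{\operatorname{Pc}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Artin groups with cyclic abelianization]{Isomorphisms and finite index embeddings of Artin groups with cyclic abelianization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an isomorphism from a non-spherical Artin group with cyclic abelianization onto any Artin group sends the standard generators to conjugates of standard generators, up to a global inversion. When no label is $\infty$, the same holds for embeddings with image of finite index. As a consequence, a simply laced Artin group determines its Coxeter graph among all Artin groups.

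\smallskip\noindent
{\bf AMS Subject Classification\ \ } Primary: 20F36, secondary: 20F55, 20F65.

\smallskip\noindent
{\bf Keywords\ \ } Artin groups, isomorphism problem, automorphisms, embeddings.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

A \emph{Coxeter graph} $\Gamma$ is given by a finite set $S$ and a label $m_{s,t}=m_{t,s}\in\{2,3,\dots,\infty\}$ for each pair of distinct elements of $S$. Only the pairs with $m_{s,t}\ge3$ are drawn as edges. Writing $\Pi(a,b,m)$ for the first $m$ letters of $abab\cdots$, the \emph{Artin group} of $\Gamma$ is
\[
A[\Gamma]=\langle S\mid \Pi(s,t,m_{s,t})=\Pi(t,s,m_{s,t})\text{ whenever }m_{s,t}<\infty\rangle\,.
\]
Adding the relations $s^2=1$ gives the \emph{Coxeter group} $W[\Gamma]$. The graph is \emph{spherical} if $W[\Gamma]$ is finite, and \emph{simply laced} if all its labels are $2$ or $3$.

Maps between Artin groups have so far been studied one family at a time. Automorphisms are known, for instance, for braid groups~\cite{DG}, in types $B_n$, $\tilde A_n$ and $\tilde C_n$~\cite{CC}, in type $D_n$ for $n\ge5$~\cite{CasPar,PS3}, and for several classes of two-dimensional groups~\cite{Crisp,Vas2}. In type $\tilde A_n$, $n\ge4$, Paris and Soroko~\cite{PS1} went on to classify all endomorphisms (see also~\cite{Castel,PS2}). The \emph{isomorphism problem}, which asks when two graphs define the same Artin group, is in a similar state. It is solved for right-angled groups~\cite{Droms}, for groups of large type~\cite{Vas1,MV}, and within the classes of spherical groups~\cite{Paris04} and of spherical or affine groups~\cite{HNRSV}. In much of this work the decisive step is to find the possible images of a standard generator, using a surface or a two-dimensional complex on which the group acts. Neither tool is available for a general graph, even a simply laced one.

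Here we carry out that step for isomorphisms of every non-spherical Artin group with cyclic abelianization, in any dimension and with an arbitrary Artin group as target (Theorem~\ref{thm2_1}). When no label is $\infty$, the argument also covers finite index embeddings. This solves the isomorphism problem for all simply laced Artin groups (Theorem~\ref{thm2_3}). It also shows that the pure subgroup is characteristic whenever the abelianization is cyclic, which answers a question of Soroko~\cite[Question~1]{Soroko} for these groups.

We rely on two results from recent preprints of OpenAI: the $K(\pi,1)$ conjecture~\cite{OA1} and the fact that intersections of parabolic subgroups are parabolic~\cite{OA2}. Both are stated in Theorem~\ref{thm3_1}. We do not assume that the Deligne complex is CAT(0). Instead we use the Hecke algebra to transfer galleries from the Deligne complex to the Davis complex, and apply this to the top-dimensional cycles carried by free abelian subgroups. Extending geodesics inside the support of such a cycle is an idea of Bestvina--Kleiner--Sageev~\cite{BKS}. In dimension two, flats and abelian subgroups of Artin groups were analyzed by Huang--Osajda~\cite{HO} and Martin--Przytycki~\cite{MP}. The general plan of recognizing spherical parabolic subgroups first follows Crisp~\cite{Crisp} and Vaskou~\cite{Vas1}.

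The results are stated in Section~\ref{sec2}. Section~\ref{sec3} collects the tools, and the theorems are proved in Section~\ref{sec4}.

\section{Definitions and statements}\label{sec2}

We denote by $\omega\colon A[\Gamma]\to W[\Gamma]$ the natural epimorphism, and by $P[\Gamma]$ its kernel, the \emph{pure} Artin group. A \emph{meridian} is a conjugate in $A[\Gamma]$ of an element of $S$. We call $\Gamma$ \emph{odd-connected} if any two vertices are joined by a path whose labels are finite and odd. This holds exactly when $A[\Gamma]$ has cyclic abelianization, and in that case all meridians are conjugate. A connected simply laced graph is odd-connected.

Our main result is the following.

\begin{thm}\label{thm2_1}
Let $\Gamma$ be odd-connected and not spherical, let $\Lambda$ be any Coxeter graph, and let $\varphi\colon A[\Gamma]\to A[\Lambda]$ be an injective homomorphism. Assume one of the following.
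\begin{itemize}
\item[(a)] $\varphi$ is surjective.
\item[(b)] $\Gamma$ has no label $\infty$, and the image of $\varphi$ has finite index.
\end{itemize}
Then there is $\varepsilon\in\{\pm1\}$ such that $\varphi(s)^\varepsilon$ is a meridian for every $s\in S$.
\end{thm}

Two Coxeter generating sets of a group are \emph{angle-compatible} if every subset of the first that has at most two elements and generates a finite group is conjugate to a subset of the second.

\begin{thm}\label{thm2_2}
Let $\Gamma$ be odd-connected and not spherical, and let $\varphi\colon A[\Gamma]\to A[\Lambda]$ be an isomorphism. Then $\varphi(P[\Gamma])=P[\Lambda]$. The induced isomorphism $\bar\varphi\colon W[\Gamma]\to W[\Lambda]$ sends $S$ to a Coxeter generating set that is angle-compatible with the standard one.
\end{thm}

Let $J\subset S$ span a connected spherical subgraph, and let $J^\perp$ be the set of generators outside $J$ that commute with $J$. Suppose that $S\setminus(J\cup J^\perp)$ is the union of two disjoint non-empty sets, with all labels between them equal to $\infty$. Conjugating one of these sets by the longest element of $\langle J\rangle\le W[\Gamma]$ produces a new Coxeter generating set. This operation is an \emph{elementary twist}, and it does not change the isomorphism type of the Artin group~\cite[Theorem~4.5]{BMMN}. If no elementary twist is possible, then $\Gamma$ is \emph{twist-rigid}. Every graph without the label $\infty$ is twist-rigid. Caprace and Przytycki~\cite[Theorem~1.1]{CP}, extending~\cite{CM}, proved that two angle-compatible Coxeter generating sets are conjugate if one of them is twist-rigid. With Theorem~\ref{thm2_2} this leads to the following.

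\begin{thm}\label{thm2_3}
Suppose that each connected component of $\Gamma$ is either spherical, or odd-connected and twist-rigid. For example, $\Gamma$ may be any simply laced graph. Then, for every Coxeter graph $\Lambda$, we have $A[\Gamma]\simeq A[\Lambda]$ if and only if $\Gamma$ and $\Lambda$ are isomorphic as labeled graphs.
\end{thm}

The three theorems are proved in Section~\ref{sec4}. We first draw some consequences.

\begin{corl}\label{corl2_4}
If $A[\Gamma]$ has cyclic abelianization, then $P[\Gamma]$ is a characteristic subgroup.
\end{corl}

\begin{proof}
The spherical case is due to Franco and Paris~\cite{FP}. The other cases are contained in Theorem~\ref{thm2_2}.
\end{proof}

As in~\cite{PS1}, let $\Aut^*(\Gamma)$ be the group of automorphisms of $A[\Gamma]$ generated by the symmetries of $\Gamma$ and by the involution that inverts every standard generator.

\begin{corl}\label{corl2_5}
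Let $\Gamma$ be odd-connected, twist-rigid and not spherical. Every automorphism of $A[\Gamma]$ is the composite of an inner automorphism, an element of $\Aut^*(\Gamma)$, and an automorphism of the form $s\mapsto p_s\,s\,p_s^{-1}$ with $p_s\in P[\Gamma]$.
\end{corl}

\begin{proof}
By Theorems~\ref{thm2_1} and~\ref{thm2_2} and by~\cite{CP}, we can compose with automorphisms of the first two kinds so that $\varphi(s)$ is a meridian and $\omega(\varphi(s))=s$ for all $s$. Then apply Lemma~\ref{lem3_2}\,(2) below with $X=\{s\}$.
\end{proof}

M\"uhlherr's twist conjecture states that angle-compatible Coxeter generating sets are related by elementary twists and a conjugation. See~\cite{Fio} for recent work on it, which we do not use. Theorem~\ref{thm2_2} transfers the conjecture to Artin groups.

\begin{corl}\label{corl2_6}
Let $\Gamma$ be odd-connected and not spherical, and assume that the twist conjecture holds for $W[\Gamma]$. Then $A[\Gamma]\simeq A[\Lambda]$ if and only if $\Lambda$ is obtained from $\Gamma$ by elementary twists.\qed
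\end{corl}

\begin{rem}
Theorem~\ref{thm2_1} fails if $\Gamma$ is not odd-connected: the pure subgroup is not characteristic in a free group of rank two, nor in type $\tilde C_n$ (see~\cite[Section~5.1]{Soroko}). Case~(b) fails for braid groups, as one sees by multiplying all generators by a central element. We do not decide whether the automorphisms of the third kind in Corollary~\ref{corl2_5} are inner, and we do not treat embeddings of infinite index.
\end{rem}

\section{Preliminaries}\label{sec3}

In this section $\Gamma$ is arbitrary, $A=A[\Gamma]$ and $W=W[\Gamma]$. We write $\lg$ for the word length in $W$, and $\xi\colon A\to\Z$ for the exponent sum. Standard facts about Coxeter groups can be found in~\cite{Davis}.

\subsection{Parabolic subgroups}

For $X\subset S$, let $\Gamma_X$ be the subgraph spanned by $X$, and let $A_X\le A$ and $W_X\le W$ be the subgroups generated by $X$. Then $A_X\simeq A[\Gamma_X]$ by~\cite{Lek}. A conjugate of $A_X$ is a \emph{parabolic subgroup} of \emph{rank} $|X|$. It is \emph{spherical} if $W_X$ is finite, and \emph{maximal spherical} if $X$ is maximal with this property. An element is \emph{elliptic} if it lies in a spherical parabolic subgroup. We denote by $d(\Gamma)$ the largest cardinality of a spherical subset of $S$.

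For spherical $X$, let $w_X$ be the longest element of $W_X$, let $\Delta_X$ be its positive lift to $A_X$, and put $z_X=\Delta_X^2$. This element is central in $A_X$, and no non-zero power of it lies in $A_Y$ for $Y\subsetneq X$. If $\Gamma_X$ is connected, then the product of the elements of $X$, taken in any order, is a root of $z_X$~\cite{BS}. For a chain $X_1\subsetneq\dots\subsetneq X_k$ of non-empty spherical subsets, the elements $z_{X_i}$ therefore generate a copy of $\Z^k$.

The first ingredient is the following.

\begin{thm}[OpenAI~\cite{OA1}, {\cite[Theorem~1.1 and Corollary~1.2]{OA2}}]\label{thm3_1}
Let $\Gamma$ be any Coxeter graph.
\begin{itemize}
\item[(1)] The Salvetti complex of $A[\Gamma]$ is aspherical.
\item[(2)] Every intersection of parabolic subgroups of $A[\Gamma]$ is parabolic.\qed
\end{itemize}
\end{thm}

The Salvetti complex has one cell $e_X$ of dimension $|X|$ for each spherical $X$, and the cells $e_Y$ with $Y\subset X$ form the Salvetti complex of $A_X$. So $A$ is torsion-free and has cohomological dimension $d(\Gamma)$.

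By~(2), every subset $E\subset A$ lies in a smallest parabolic subgroup $\Pc(E)$. An element that commutes with $E$ normalizes $\Pc(E)$. A parabolic subgroup of $A$ contained in $A_X$ is a parabolic subgroup of $A_X$~\cite{BP}. In particular, nested parabolic subgroups of the same rank are equal.

The next lemma is a variant of the retraction used in~\cite{Lek,ChPa}.

\begin{lem}\label{lem3_2}
Let $X\subset S$, and let $N$ be the normalizer of $W_X$ in $W$.
\begin{itemize}
\item[(1)] There is a homomorphism $\rho_X\colon\omega^{-1}(N)\to A_X\rtimes\Aut(\Gamma_X)$ which is the identity on $A_X$. It maps $\omega^{-1}(W_X)$ to $A_X$, and $\omega\circ\rho_X=\omega$ on $\omega^{-1}(W_X)$.
\item[(2)] A meridian in $\omega^{-1}(W_X)$ is conjugate within $\omega^{-1}(W_X)$ to an element of $X$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Let $V$ be the real vector space with basis the simple roots, and let $U\subset V^*$ be the interior of the Tits cone. Let $M$ be the complement of the reflection hyperplanes in $U+iV^*$. By~\cite{Lek} we have $A=\pi_1(M/W)$, with base point in the fundamental chamber. Define $V_X$ and $M_X$ in the same way for $W_X$.

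An element of $N$ that is shortest in its $W_X$-coset permutes the simple roots of $X$. Hence $N$ acts on $V_X$ through $W_X\rtimes\Aut(\Gamma_X)$. Restricting linear forms to $V_X$ gives an $N$-equivariant map $M\to M_X$. It respects the fundamental chambers and the standard loops representing the elements of $X$. We let $\rho_X$ be the induced map from $\pi_1(M/N)$ to the orbifold fundamental group of $M_X/(W_X\rtimes\Aut(\Gamma_X))$, which is $A_X\rtimes\Aut(\Gamma_X)$.

(2) Let $gsg^{-1}\in\omega^{-1}(W_X)$ with $s\in S$, and let $v$ be the shortest element of $W_X\,\omega(g)$. Then $vs=tv$ for some $t\in W_X$. Since $\lg(tv)=\lg(t)+\lg(v)$, we have $t\in X$, and the positive lift $\tilde v$ of $v$ satisfies $\tilde vs=t\tilde v$. So $g\tilde v^{-1}$, which lies in $\omega^{-1}(W_X)$, conjugates $t$ to $gsg^{-1}$.
\end{proof}

\begin{lem}\label{lem3_3}
Let $Q$ be a parabolic subgroup of $A$, let $g\in A$, and let $n\ne0$.
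\begin{itemize}
\item[(1)] If $g$ normalizes $Q$, then a non-zero power of $g$ acts on $Q$ as an inner automorphism.
\item[(2)] If $g^n\in Q$, then $g\in Q$.
\item[(3)] If $X$ is spherical, then $\Pc(z_X^n)=A_X$.
\item[(4)] If $J$ is maximal spherical, then the normalizer of $A_J$ and the centralizer of $z_J^n$ are both equal to $A_J$.
\end{itemize}
\end{lem}

\begin{proof}
Let $R_X$ be the group of those elements of the normalizer of $A_X$ which $\rho_X$ sends into $\Aut(\Gamma_X)$. Since $\rho_X$ is the identity on $A_X$, this normalizer is $A_X\rtimes R_X$, and $R_X$ acts on $A_X$ through the finite group $\Aut(\Gamma_X)$. This proves~(1).

For~(2) we may assume that $Q=\Pc(g^n)=A_X$. Then $g$ normalizes $A_X$, and its image in the torsion-free group $R_X$ has finite order. So $g\in A_X$.

For~(3), write $\Pc(z_X^n)=aA_Ya^{-1}$ with $a\in A_X$ and $Y\subset X$. Then $z_X^n\in A_Y$, so $Y=X$.

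By~(3), in~(4) it suffices to show that $R_J$ is trivial. Otherwise $R_J$ contains an element $r\neq1$ that centralizes $A_J$. Put $k=|J|$. Consider the cellular cochain of the Salvetti complex, with coefficients in $\Z A$, that takes the value $1$ on $e_J$ and $0$ on the other $k$-cells (compare~\cite{DO}). It is a cocycle because $J$ is maximal. Let $c$ be the restriction of its class to
\[
H^k(A_J;\Z A)=\bigoplus_{A_Jh\in A_J\backslash A}H^k(A_J;\Z[A_Jh])\,.
\]
Then $c$ lies in the summand $H^k(A_J;\Z A_J)$ and generates it as a module. This summand is non-zero because $A_J$ has cohomological dimension $k$. Being restricted from $A$, the class $c$ is fixed by $r$. But $r$ moves it to the summand of the coset $A_Jr\ne A_J$, a contradiction.
\end{proof}

\subsection{Dihedral groups and the Hecke algebra}

Let $3\le m=m_{s,t}<\infty$, and let $Z$ be the center of $A_{s,t}=\langle s,t\rangle$. It is an infinite cyclic group on which $\xi$ is injective. The quotient $A_{s,t}/Z$ is $\Z/2*\Z/m$ for odd $m$, and $\Z/\frac m2*\Z$ for even $m$. We use three standard consequences. The centralizer of $s$ in $A_{s,t}$ is $\langle s\rangle Z$. The centralizer of the commutator subgroup is $Z$. Finally, $A_{s,t}$ contains a free group of rank two.

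For $q\in\mathbb C^*$, the Burau representation of $A_{s,t}$ is given by
\[
\beta_q(s)=\begin{pmatrix}-q&1\\0&1\end{pmatrix},\qquad
\beta_q(t)=\begin{pmatrix}1&0\\4q\cos^2(\pi/m)&-q\end{pmatrix}.
\]
At $q=1$ it is the reflection representation of $W_{s,t}$. At $q=-1$ its projective image is a Fuchsian triangle group isomorphic to $A_{s,t}/Z$, so $\ker\beta_{-1}\subset Z$ (see also~\cite{LX}). At $q=e^{2\pi i/m}$ both matrices fix the vector $(1,1+q)$, so that $\tr\beta_q(g)=1+(-q)^{\xi(g)}$ for all $g$.

\begin{lem}\label{lem3_4}
Let $x,y\in A$ be $k$-th powers of meridians, with $\Pi(x,y,n)=\Pi(y,x,n)$ for some $n\ge3$. Assume that $\omega(x)$ and $\omega(y)$ do not commute. Then $k=\pm1$, and $\{\omega(x),\omega(y)\}$ is conjugate to a subset of $S$.
\end{lem}

\begin{proof}
The integer $k$ is odd, and $\omega(x),\omega(y)$ are reflections generating a finite group. After a conjugation they lie in some $W_{s,t}$ with $3\le m=m_{s,t}<\infty$. Applying $\rho_{\{s,t\}}$ and Lemma~\ref{lem3_2}, we may assume that $x,y$ are $k$-th powers of meridians of $A_{s,t}$.

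For $q$ near $1$ the matrices $\beta_q(x),\beta_q(y)$ act irreducibly, so $\beta_q(xy)^n$, which commutes with them, is scalar. Since $q^{-k}\beta_q(xy)$ has determinant $1$, the Laurent polynomial $f(q)=q^{-k}\tr\beta_q(xy)$ takes finitely many values near $1$. Hence $f$ is the constant $2\cos\theta$, where $\theta\notin\pi\Z$ is the rotation angle of $\omega(xy)$.

If $|k|\ge2$, choose $q\ne-1$ with $(-q)^k=1$. Then $\beta_q(x)=\beta_q(y)=1$ and $f(q)=\pm2$, which is impossible. So $k=\pm1$. Evaluating $f$ at $e^{2\pi i/m}$ now gives $\cos\theta=\cos(2\pi/m)$. Thus the mirrors of $\omega(x)$ and $\omega(y)$ bound a chamber of $W_{s,t}$.
\end{proof}

Let $s_1\cdots s_n$ be a reduced expression of $w\in W$. An element $s_1^{k_1}\cdots s_n^{k_n}\in A$ with all $k_i\neq0$ is called a \emph{reduced product} with \emph{word} $s_1\cdots s_n$ and \emph{type} $w$. The second ingredient is that such products behave like minimal galleries in a building.

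\begin{lem}\label{lem3_5}
\begin{itemize}
\item[(1)] The type of a reduced product depends only on the element of $A$ that it represents.
\item[(2)] Let $X$ be spherical with $|X|\le2$, and let $v$ be the shortest element of $W_Xv$. If $b,b'$ are reduced products of type $v$, and $xb=b'$ with $x\in A_X$, then $x=1$.
\item[(3)] Two equal reduced products with the same word have the same exponents.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mathcal H$ be the Hecke algebra of $W$ over $\Z[q^{\pm1}]$, with basis $(T_w)_{w\in W}$ and relations $(T_s-1)(T_s+q)=0$. The assignment $s\mapsto T_s$ defines a homomorphism $A\to\mathcal H^\times$. We have $T_s^k=a_k(T_s-1)+1$, where $a_k=(1-(-q)^k)/(1+q)$ is non-zero for $k\ne0$. So a reduced product of type $w$ maps to $\mu T_w$, with $\mu\ne0$, plus a combination of $T_{w'}$ with $\lg(w')<\lg(w)$. This proves~(1).

For~(2), let $\sum_{u\in W_X}x_uT_u$ be the image of $x$, and let $\mu T_v$ be the leading term of $b$. The other terms of $b$ lie in cosets different from $W_Xv$. So the coefficient of $T_{uv}$ in the image of $xb$ is $\mu x_u$. Comparing with $b'$, we get $x_u=0$ for $u\neq1$, that is, $x$ maps to a scalar. If $A_X$ is abelian, then $x$ is a reduced product, and $x=1$ by~(1). Otherwise, the characters $T_s\mapsto1$ and $T_s\mapsto-q$ show that the scalar is $1$ and that $\xi(x)=0$. Since $\beta_{-1}$ factors through the Hecke algebra of $W_X$, the element $x$ is central in $A_X$. Hence $x=1$.

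Part~(3) follows by induction from~(2) with $|X|=1$.
\end{proof}

\begin{lem}\label{lem3_6}
Let $m=m_{s,t}<\infty$, and let $s'\in\{s,t\}$ be the last letter of $\Pi(t,s,m)$. Let $u,u'$ be reduced products with word $\Pi(t,s,m-1)$. If $s^ku'=us'^{\,l}$ with $|k|\ge2$ and $l\ne0$, then $us'u^{-1}=s$.
\end{lem}

\begin{proof}
This is clear for $m=2$. For $m\ge3$, Crisp~\cite[Lemma~39]{Crisp} lists the cyclically reduced relations of $A_{s,t}$ with $2m$ syllables. Up to cyclic permutation, inversion and exchange of $s$ and $t$, they are the words $s^n\,\Pi(t,s,m-1)\,s'^{\,-n}\,\Pi(t,s,m-1)^{-1}$. In our relation, $s^k$ must be one of the two syllables with exponent $\pm n$. So the exponents of $u$ are all $1$ or all $-1$, and in both cases $su=us'$.
\end{proof}

\subsection{The Deligne and Davis complexes}

Let $K$ be the geometric realization of the poset of spherical subsets of $S$. It is the union of the cubes $\square_I$ that realize the intervals $[\varnothing,I]$. The \emph{mirror} $K_s$ is spanned by the subsets containing $s$. Take copies $gK$ of $K$, and identify $gx$ with $g'x$ when $g^{-1}g'$ lies in the subgroup generated by $\{s\mid x\in K_s\}$. For $g\in A$ this gives the \emph{Deligne complex} $D$, and for $g\in W$ the \emph{Davis complex} $\Sigma$. Both have dimension $d=d(\Gamma)$.

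The complex $D$ is contractible by Theorem~\ref{thm3_1} and~\cite{CD}, and its point stabilizers are the spherical parabolic subgroups. The complex $\Sigma$ is a proper CAT(0) space for Moussong's metric~\cite[Chapter~12]{Davis}. Near a wall it splits as the product of the wall and an interval. So a geodesic that meets a wall without being contained in it crosses that wall.

We call the elements of $A$ \emph{chambers}, and the cosets $g\langle s\rangle$ \emph{$s$-panels}. A \emph{gallery} with word $s_1\cdots s_n$ is a sequence of chambers $g_0,\dots,g_n$ such that each $g_{i-1}^{-1}g_i$ is a non-zero power of $s_i$. If the word is a reduced expression of $w$, then the gallery is \emph{reduced} of \emph{type} $w$.

Let $F\simeq\Z^d$ be a subgroup of $A$ with no non-trivial elliptic element. Then $F\backslash D$ is a $d$-dimensional classifying space for $F$, so its $d$-cycles form an infinite cyclic group. A generator lifts to an $F$-invariant chain
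\[
c_F=\sum_{g\in A}g\,c_g\,,\qquad c_g=\sum_{|I|=d}c(g,I)\,\square_I\,.
\]
We put $\Omega_F=\{g\mid c_g\ne0\}$. This set consists of finitely many $F$-orbits. Since $F$ acts freely on the panels, each panel meets $\Omega_F$ in a finite set. We have the following properties.
\begin{itemize}
\item[(C1)] The boundary of $c_g$ is supported in the mirrors.
\item[(C2)] If $c(g,I)\ne0$ and $s\in I$, then $c(gs^k,I)\neq0$ for some $k\ne0$.
\item[(C3)] If $F\le g_0A_Tg_0^{-1}$, then $c(g,I)\ne0$ implies $g\in g_0A_T$ and $I\subset T$.
\end{itemize}
The first two hold because $c_F$ is a cycle. The third holds because the Deligne complex of $A_T$, translated by $g_0$, is a contractible $F$-invariant subcomplex of $D$, and so already carries the generator.

The third ingredient consists of three facts about Coxeter groups.

\begin{thm}\label{thm3_7}
\begin{itemize}
\item[(1)] \textup{(Brink--Howlett~\cite{BH})} There are only finitely many \emph{cone types} $\{v\in W\mid \lg(wv)=\lg(w)+\lg(v)\}$, $w\in W$.
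\item[(2)] \textup{(Krammer~\cite[Theorem~6.8.2]{Krammer})} Every abelian subgroup of $W$ has a finite index subgroup that is conjugate into a product $H_1\times\dots\times H_k$ with $H_i\le W_{T_i}$. Here the sets $T_i$ are connected, non-spherical, disjoint and commute with each other. The group $H_i$ is the translation subgroup if $T_i$ is affine, and is infinite cyclic otherwise.
\item[(3)] \textup{(Deodhar~\cite[Proposition~5.5]{Deodhar})} If $w\in W$ fixes the simple root of $s$, then $w$ has a reduced expression $\nu_1\cdots\nu_p$ with $\nu_j=\Pi(t_j,s_{j-1},m_j-1)$. Here $m_j=m_{s_{j-1},t_j}<\infty$, $s_{j-1}\nu_j=\nu_js_j$, and $s_0=s_p=s$.\qed
\end{itemize}
\end{thm}

\section{Proofs}\label{sec4}

We begin with the subgroups of maximal dimension that act freely on the Deligne complex. In the next three propositions $\Gamma$ has no label $\infty$, and $d=d(\Gamma)\ge2$.

\begin{prop}\label{prop4_1}
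Let $F\simeq\Z^d$ be a subgroup of $A$ with no non-trivial elliptic element. Then $F$ is conjugate into a subgroup $A_T$ such that all components of $\Gamma_T$ are affine and $d(\Gamma_T)=d$.
\end{prop}

\begin{proof}
\emph{Step 1: An abelian subgroup of $W$.}
All galleries in this proof are reduced and contained in $\Omega_F$. The \emph{state} of a gallery of type $w$ ending at $g$ consists of the orbit $Fg$ and the cone type of $w$. There are finitely many states. Up to the action of $F$, the possible continuations of a gallery, and their states, depend only on its state. Choose a gallery $\gamma$ for which the set of states of its extensions is minimal. Then every extension of $\gamma$ can be continued, in a bounded number of steps, to one with the same state as $\gamma$.

Let $g_0$ be the end of $\gamma$, and let $w_0$ be its type. Call $(h,v)\in F\times W$ a \emph{return} if $\gamma$ has an extension with the same state, with end $hg_0$ and type $w_0v$. Returns form a submonoid of $F\times W$, on which $\lg(v)$ is additive. Moreover, $g_0^{-1}hg_0$ is a reduced product of type $v$, so $h$ determines $v$ by Lemma~\ref{lem3_5}. Let $F_1\le F$ and $B\le W$ be generated by the first and second coordinates of the returns. As $F$ is abelian, $h\mapsto v$ extends to an epimorphism $F_1\to B$. The types of all extensions of $\gamma$ lie within bounded distance of $w_0B$.

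\emph{Step 2: The group $B$ has rank $d$.}
Let $C\subset\Sigma$ be the union of the cubes $w\square_I$ such that $\gamma$ has an extension of type $w$ whose end $g$ satisfies $c(g,I)\neq0$. Let $o\in K\subset\Sigma$ be the vertex $\varnothing$, which lies on no wall. We claim that, for $x\in C\setminus\{o\}$, the geodesic $[o,x]$ can be prolonged beyond $x$ inside $C$.

Write $x=wx'$ with $x'\in\square_I$ and $w,g,I$ as above. Let $X=\{s\mid x'\in K_s\}$, a subset of $I$. By~(C2) we can continue the gallery with letters of $X$, keeping $c(g,I)\neq0$, until $w$ is the longest element of $wW_X$. This does not change $x$. Consider the chain
\[
\sum_{v\in W_X}(-1)^{\lg(v)}\,wv\,c_g
\]
of $\Sigma$. Its support contains $x$. By~(C1), the support of its boundary does not contain $x$, because the terms on the mirrors of $X$ cancel. So it induces a non-zero $(d-1)$-cycle in the link of $x$, which is a CAT(1) complex of dimension $d-1$. Such a cycle is not a boundary. Hence it is not contained in the open ball of radius $\pi$ around the direction of $[x,o]$, since that ball is contractible (compare~\cite[Lemma~3.1]{BKS}).

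It follows that $[o,x]$ can be prolonged by a segment contained in $wv\square_{I'}$, for some $v\in W_X$ and some $I'$ with $c(g,I')\ne0$. The prolonged geodesic crosses every wall through $x$. So $wv$ is the longest element of $wW_X$, that is, $v=1$. This proves the claim.

Since $C$ is closed, these geodesics can be prolonged indefinitely inside $C$. Fix a $d$-cube $\square\subset C$, and let $R$ be its maximal distance from $o$. For $t\ge1$, the geodesic contraction of $\Sigma$ toward $o$ with ratio $1/t$ is $(1/t)$-Lipschitz. It maps the part of $C$ within distance $tR$ of $o$ onto a set containing $\square$. So this part has $d$-dimensional volume at least $t^d\operatorname{vol}(\square)$. Now $C$ lies in a bounded neighborhood of $w_0B\cdot o$, and finitely generated abelian subgroups of CAT(0) groups are undistorted. Hence $B$ has rank at least $d$. In particular, $F_1$ has finite index in $F$.

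\emph{Step 3: Conclusion.}
Let $T$ be the set of letters that occur in the second coordinates of returns. Then $F_1\le g_0A_Tg_0^{-1}$, so $F\le g_0A_Tg_0^{-1}$ by Lemma~\ref{lem3_3}\,(2). Apply Theorem~\ref{thm3_7}\,(2) to $B\le W_T$, and put $T'=T_1\cup\dots\cup T_k$. As there is no label $\infty$, we have $d(\Gamma_{T_i})\ge2$ for all $i$. So the rank of $H_i$ is at most $d(\Gamma_{T_i})$, with equality only if $T_i$ is affine. Since $\sum_id(\Gamma_{T_i})\le d$ and $B$ has rank $d$, all $T_i$ are affine and $d(\Gamma_{T'})=d$.

It remains to show that $T'=T$. Take a return $(h,u)$ such that $u$ involves all letters of $T$. Replacing it by a power, we may assume that $u\in H=vW_{T'}v^{-1}$ for some $v\in W_T$. The walls separating $v$ from $u^jv$ are walls of reflections of $H$. So at most $2\lg(v)$ of the walls separating $1$ from $u^j$ are not walls of $H$. If some wall separating $1$ from $u$ were not a wall of $H$, then its translates by $1,u,\dots,u^{j-1}$ would be $j$ distinct such walls, because $\lg(u^j)=j\lg(u)$. This is impossible for large $j$. The reflections in the walls separating $1$ from $u$ generate $W_T$. So $H=W_T$, and $T'=T$.
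\end{proof}

\begin{prop}\label{prop4_2}
Let $F$ and $T$ be as in Proposition~\ref{prop4_1}. For $g\in\Omega_F$ and $s\in T$, the panel $g\langle s\rangle$ contains exactly one other chamber $g\cdot s$ of $\Omega_F$. This defines a right action of $W_T$ on $\Omega_F$.
\end{prop}

\begin{proof}
The Davis chamber of $W_T$ is a product of simplices, whose boundary is the union of the mirrors. By~(C1) and~(C3), for $g\in\Omega_F$ the chain $c_g$ is a non-zero multiple of its fundamental chain. By~(C2), each panel $g\langle s\rangle$ with $s\in T$ then contains at least two chambers of $\Omega_F$.

Let $X\subset T$ with $|X|\le2$. Take two galleries in $\Omega_F$ of type $w_X$ that start at $g$, and let $ga$ and $ga'$ be their ends. We show that $a=a'$. The case $|X|=1$ gives the first assertion, and the case $|X|=2$ gives the braid relations.

Choose a translation $\lambda\in W_T$ that has a reduced expression beginning with $w_X$. Then $\lg(\lambda^j)=j\lg(\lambda)$ for $j\ge0$. Extend the first gallery to a reduced gallery $g=g_0,\dots,g_n$ in $\Omega_F$ of type $\lambda$, with word $s_1\cdots s_n$. For each $i$, choose an $F$-equivariant permutation $\sigma_i$ of $\Omega_F$ that sends $g_{i-1}$ to $g_i$ and moves every chamber to a different chamber of its $s_i$-panel. This is possible because $F$ acts freely on the panels.

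The product $\sigma_n\cdots\sigma_1$ permutes the finite set $F\backslash\Omega_F$. So for every sufficiently divisible $j$, the first gallery extends to a reduced gallery of type $\lambda^j$ ending in $Fg$. The same is true of the second. We obtain $h,h'\in F$ with $g^{-1}hg=ab$ and $g^{-1}h'g=a'b'$, where $b,b'$ are reduced products of type $w_X\lambda^j$. The relation $hh'=h'h$ gives
\[
(a'^{-1}a)\,(b\,a'b')=b'ab\,.
\]
Both $b\,a'b'$ and $b'ab$ are reduced products of type $w_X\lambda^{2j}$, which is shortest in its $W_X$-coset. So $a=a'$ by Lemma~\ref{lem3_5}\,(2).
\end{proof}

We call the $W_T$-orbits in $\Omega_F$ the \emph{apartments} of $F$. For $g\in\Omega_F$, the element $g^{-1}(g\cdot w)$ is a reduced product of type $w$, with any prescribed reduced word for $w$. In particular, $W_T$ acts freely. The stabilizer in $F$ of the apartment $g\cdot W_T$ has finitely many orbits on it. The formula $hg=g\cdot v(h)$ therefore embeds this stabilizer in $W_T$ as a subgroup of finite index. So the stabilizer has rank $d$, and has finite index in $F$.

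\begin{prop}\label{prop4_3}
Let $F_0\times E$ be a subgroup of $A$ with no non-trivial elliptic element, where $F_0\simeq\Z^{d-1}$ and $E$ is free of rank two. Then every $z\in F_0$ has a non-zero power that commutes with a meridian.
\end{prop}

\begin{proof}
\emph{Step 1: Two apartments that branch.}
Let $a,b$ be a basis of $E$, and put $F_e=F_0\times\langle e\rangle$ for $e\in E\setminus\{1\}$. In $H_d(F_0\times E)\simeq H_1(E)$, the class of $F_{ab}$ is the sum of the classes of $F_a$ and $F_b$, and is non-zero. Since $(F_0\times E)\backslash D$ has dimension $d$, the same relation holds between the corresponding cycles. So there is a conjugate $e$ of $a$ or $b$ in $E$ such that $\Omega_F$ and $\Omega_{F'}$ have a common chamber $g$, where $F=F_{ab}$ and $F'=F_e$. Note that $F\cap F'=F_0$.

Let $T,T'$ be the subsets given by Proposition~\ref{prop4_1} for $F,F'$. Write $g\cdot w$ and $g*w$ for the two actions. Let $F_0'\le F_0$ be the finite index subgroup that preserves both apartments through $g$. For $h\in F_0'$, Lemma~\ref{lem3_5} shows that $hg=g\cdot v(h)=g*v(h)$ for a single element $v(h)$, which lies in $W_{T\cap T'}$. So $W_{T\cap T'}$ contains $\Z^{d-1}$. Each component of $T$ has a translation lattice of rank at least two, and its proper subsets are spherical. Hence $T\subset T'$, and by symmetry $T=T'$.

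The two apartments are different, since otherwise $F$ and $F'$ would be commensurable. Moving $g$ inside their intersection, we may assume that $g\cdot s\ne g*s$ for some $s\in T$.

\emph{Step 2: Following the wall.}
Replace $z$ by a power so that $z\in F_0'$ and $\lambda=v(z)$ is a translation. Suppose that $\lambda$ does not preserve the wall of $s$. Then some $\lambda^n$, $n\in\Z$, has a reduced expression beginning with $s$. Each apartment contains a gallery with this word from $g$ to $z^ng$. These galleries coincide by Lemma~\ref{lem3_5}\,(3), contradicting $g\cdot s\ne g*s$. So $\lambda$ fixes the simple root of $s$.

Write $\lambda=\nu_1\cdots\nu_p$ as in Theorem~\ref{thm3_7}\,(3). By Lemma~\ref{lem3_5}\,(3) again, the chambers $g_j=g\cdot\nu_1\cdots\nu_j$ and $g*\nu_1\cdots\nu_j$ are equal. We prove by induction on $j$ that
\[
g_j\cdot s_j\ne g_j*s_j\qquad\text{and}\qquad g_js_jg_j^{-1}=gsg^{-1}.
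\]
This holds for $j=0$. Assume it for $j-1$, and put
\begin{align*}
(x_0,x_1,x_2)&=(g_{j-1},\ g_{j-1}\cdot s_{j-1},\ g_{j-1}*s_{j-1})\,,\\
(y_0,y_1,y_2)&=(g_j,\ g_j\cdot s_j,\ g_j*s_j)\,.
\end{align*}
The $x_i$ are three distinct chambers of an $s_{j-1}$-panel. Since $s_{j-1}\nu_j=\nu_js_j$, each $u_i=x_i^{-1}y_i$ is a reduced product with word $\nu_j$. By Lemma~\ref{lem3_5}\,(2), the $y_i$ are distinct as well.

Among three distinct integers, two differ by at least $2$. So there are indices $i,i'$ with $x_{i'}=x_is_{j-1}^k$ and $|k|\ge2$. Then $s_{j-1}^ku_{i'}=u_is_j^l$ with $l\ne0$, and Lemma~\ref{lem3_6} gives $u_is_ju_i^{-1}=s_{j-1}$. Therefore
\[
g_js_jg_j^{-1}=y_is_jy_i^{-1}=x_is_{j-1}x_i^{-1}=g_{j-1}s_{j-1}g_{j-1}^{-1}\,,
\]
which completes the induction. As $g_p=zg$ and $s_p=s$, the element $z$ commutes with $gsg^{-1}$.
\end{proof}

We now compare two Artin groups, and the label $\infty$ is allowed again. Until the end of the proof of Theorem~\ref{thm2_1}, the group $G=A[\Gamma]$ is a finite index subgroup of $G'=A[\Lambda]$. The prefixes $\Gamma$- and $\Lambda$- indicate which structure is meant. Both groups have the same cohomological dimension $d$.

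\begin{lem}\label{lem4_4}
If $\Gamma$ is odd-connected, then every spherical $\Gamma$-parabolic subgroup lies in a $\Lambda$-parabolic subgroup whose graph has no label $\infty$.
\end{lem}

\begin{proof}
Let $a,b$ be vertices of $\Lambda$ with $m_{a,b}=\infty$. Then $G'$ is the amalgam of the standard parabolic subgroups obtained by deleting $a$ or $b$, over the one obtained by deleting both. The Bass--Serre tree has one orbit of edges and has vertices of infinite valence. So the finite index subgroup $G$ preserves no line.

Suppose that a generator $s$ of $G$ acts as a translation with axis $L$. Let $m=m_{s,t}$ be odd, and put $z=(st)^m=\Delta_{s,t}^2$. Since $z$ commutes with $s$, it acts on $L$ as a translation. If this translation is trivial, then $z$ fixes an edge. By Lemma~\ref{lem3_3}\,(2), so do $st$ and $\Delta_{s,t}$, and hence so does $s=(st)^{(1-m)/2}\Delta_{s,t}$, which is absurd. So $L$ is the axis of $z$. As $t$ is conjugate to $s$ and commutes with $z$, it also has axis $L$. By odd-connectedness $G$ preserves $L$, a contradiction.

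Thus every generator of $G$ fixes a vertex. If $m_{s,t}<\infty$, then the fixed subtrees of $s$ and $t$ meet. Otherwise $st$ would be a non-trivial translation, while its power $(st)^{m_{s,t}}$, which commutes with $s$ and $t$, would fix the bridge between the two subtrees. By Helly's property, every spherical $\Gamma$-parabolic subgroup $Q$ fixes a vertex. So the smallest $\Lambda$-parabolic subgroup containing $Q$ fixes a vertex too, and contains no conjugate of the translation $ab$. This holds for all such pairs $a,b$.
\end{proof}

\begin{prop}\label{prop4_5}
Let $Q$ be a spherical $\Gamma$-parabolic subgroup, and let $Q'$ be a maximal spherical $\Lambda$-parabolic subgroup. Then $Q\cap Q'$ is $\Gamma$-parabolic.
\end{prop}

\begin{proof}
By Lemma~\ref{lem3_3}\,(4) there is $z'\in G$ such that $Q'$ is the centralizer in $G'$ of each non-zero power of $z'$. After a conjugation, the smallest $\Gamma$-parabolic subgroup containing $Q\cap Q'$ is some $A_X\le Q$. We must show that $X\subset Q'$.

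The element $z'$ normalizes $A_X$, so a power of it acts on $A_X$ as an inner automorphism. Hence the center of $A_X$ lies in $Q'$. This deals with the isolated vertices of $\Gamma_X$.

Let $s,t$ be adjacent vertices in a component $Y$ of $X$. Since $z_Y\in Q'$, all roots of $z_Y$ lie in $Q'$. Let $y$ be the product of the elements of $Y\setminus\{s,t\}$. Then $sty$, $tsy$ and all their conjugates in $A_Y$ are such roots. So $Q'$ contains all $A_Y$-conjugates of $[s,t]=(sty)(tsy)^{-1}$, and hence it contains the commutator subgroup of $A_{s,t}$.

A proper parabolic subgroup of $A_{s,t}$ contains no non-trivial element of $\ker\xi$, so $\Pc([s,t])=A_{s,t}$. Therefore $z'$ normalizes $A_{s,t}$, and a power of $z'$ acts on it as conjugation by some $b\in A_{s,t}$. This $b$ centralizes the commutator subgroup, so it is central in $A_{s,t}$. Thus $s,t\in Q'$.
\end{proof}

\begin{prop}\label{prop4_6}
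Under the hypotheses of Theorem~\ref{thm2_1}, every $\Gamma$-meridian is $\Lambda$-elliptic.
\end{prop}

\begin{proof}
It suffices to find a non-trivial element that is elliptic for both structures. Indeed, Proposition~\ref{prop4_5} then gives a non-trivial $\Gamma$-parabolic subgroup of $\Lambda$-elliptic elements. It contains a $\Gamma$-meridian, and all $\Gamma$-meridians are conjugate. Suppose that there is no such element. We have $d\ge2$, because $\Gamma$ has an edge with an odd label.

A spherical $\Gamma$-parabolic subgroup of rank $d$ contains a copy of $\Z^d$. By Lemma~\ref{lem4_4} we can apply Proposition~\ref{prop4_1} to this copy, inside a $\Lambda$-parabolic subgroup. So $\Lambda$ has a subgraph $\Lambda_T$ without the label $\infty$, with affine components, and with $d(\Lambda_T)=d$. Delete a non-separating vertex from each component. What remains is a spherical set $J=\{a_1,\dots,a_d\}$, which we can number so that $m_{a_1,a_2}\ge3$. It is maximal spherical in $\Lambda$.

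Let $F_0\simeq\Z^{d-1}$ be generated by the elements $z_{\{a_1,\dots,a_i\}}$ for $2\le i\le d$, and let $E\le\langle a_1,a_2\rangle$ be free of rank two. They generate a subgroup $F_0\times E$ of $\langle J\rangle$. Replacing their generators by powers, we may assume that it lies in $G$. It has no non-trivial $\Gamma$-elliptic element. It also lies in a $\Gamma$-parabolic subgroup without the label $\infty$. This is trivial in Case~(b). In Case~(a) the graph $\Lambda$ is odd-connected, since $G'=G$ has cyclic abelianization, and Lemma~\ref{lem4_4} applies with $\Gamma$ and $\Lambda$ exchanged.

By Proposition~\ref{prop4_3}, a non-zero power of $z_J$ commutes with a $\Gamma$-meridian. By Lemma~\ref{lem3_3}\,(4) this meridian lies in $\langle J\rangle$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2_1}]
For a $\Gamma$-meridian $r$, let $U(r)$ be the intersection of the maximal spherical $\Gamma$-parabolic subgroups containing $r$. Define $U'(r)$ in the same way for $\Lambda$, using Proposition~\ref{prop4_6}. These are spherical parabolic subgroups, and both constructions commute with conjugation by $G$. So their ranks do not depend on $r$. If a $\Gamma$-meridian $r_1$ lies in $U(r)$, then $U(r_1)\subset U(r)$, and hence $U(r_1)=U(r)$. The same holds for $U'$.

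\emph{Step 1: $U(r)=\langle r\rangle$.}
We may assume that $U(r)=A_X$, so that $U(s)=A_X$ for all $s\in X$. Since $\Gamma$ is odd-connected and not spherical, there are $s\in X$ and $t\notin X$ with $m_{s,t}$ odd. The element $z_{s,t}$ commutes with $s$, so it normalizes $A_X$. By Lemma~\ref{lem3_3}\,(1), a non-zero power of it commutes with $z_X$. By Lemma~\ref{lem3_3}\,(3), $z_X$ then normalizes $A_{s,t}$.

So some $z_X^k$ with $k\neq0$ acts on $A_{s,t}$ as an inner automorphism. This automorphism fixes $s$, so it is conjugation by a power $s^j$. Hence $y=s^{-j}z_X^k\in A_X$ commutes with $t$. If $y\ne1$, then the parabolic subgroup $A_X\cap tA_Xt^{-1}$ contains a meridian $r_1$, and $A_X=U(r_1)=tA_Xt^{-1}$. This is false, because $tst\notin W_X$. So $z_X^k=s^j$, and $A_X=\Pc(z_X^k)=\langle s\rangle$. Thus $U(r)$ has rank one, and equals $\langle r\rangle$.

\emph{Step 2: $U'=U'(r)$ has rank one.}
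Let $Q$ be a maximal spherical $\Gamma$-parabolic subgroup containing $r$. Choose $z$ such that $Q$ is the centralizer in $G$ of each non-zero power of $z$. Since $z$ commutes with $r$, it normalizes $U'$. Passing to a power, we may assume that it acts on $U'$ as conjugation by some $a\in U'$. Then $Z(U')\cap G\le Q$. As $Q$ is arbitrary, Step~1 gives $Z(U')\cap G\le\langle r\rangle$. So $\langle r\rangle$ is commensurable with $Z(U')$.

The same is true of every $\Gamma$-meridian in $U'$. By Lemma~\ref{lem3_3}\,(2), meridians that generate commensurable subgroups are equal. So $r$ is the only $\Gamma$-meridian in $U'$. By Proposition~\ref{prop4_5} and Theorem~\ref{thm3_1}\,(2), the group $Q\cap U'$ is $\Gamma$-parabolic. Hence $Q\cap U'=\langle r\rangle$.

Now $a$ commutes with $z$, so a non-zero power of $a$ lies in $Q\cap U'=\langle r\rangle$, and a further power is central in $U'$. So a non-zero power of $z$ centralizes $U'$. This gives $U'\cap G\le Q\cap U'=\langle r\rangle$. Thus $U'$ is virtually cyclic, and has rank one.

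\emph{Step 3: The exponent.}
By Step~2 there is $k\ne0$ such that every $\Gamma$-meridian is the $k$-th power of a $\Lambda$-meridian. The graph $\Lambda$ is not spherical, since otherwise $G'=U'$ would be cyclic. So the image of $G$ in $W[\Lambda]$ is infinite. By odd-connectedness there are $s,t\in S$ with $m_{s,t}$ odd whose images in $W[\Lambda]$ are different. These images satisfy an Artin relation of odd length, so they do not commute. Lemma~\ref{lem3_4} gives $k=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2_2}]
Both graphs are odd-connected, so each pure subgroup is the normal closure of the square of a single meridian. By Theorem~\ref{thm2_1} we get $\varphi(P[\Gamma])=P[\Lambda]$, and $\bar\varphi$ maps the set of reflections onto the set of reflections.

If $3\le m_{s,t}<\infty$, then Lemma~\ref{lem3_4} shows that $\{\bar\varphi(s),\bar\varphi(t)\}$ is conjugate to a pair of standard generators. Suppose that $m_{s,t}=2$. A finite group generated by two reflections lies in a finite parabolic subgroup of rank two. So, after a conjugation, $\bar\varphi(W_{s,t})$ lies in a finite group $\langle a,b\rangle$, where $a,b$ are vertices of $\Lambda$. For the same reason, $\bar\varphi^{-1}(\langle a,b\rangle)$ lies in a parabolic subgroup of rank two of $W[\Gamma]$. That subgroup contains $W_{s,t}$, and so equals it. Hence $\bar\varphi(W_{s,t})=\langle a,b\rangle$, and $\{\bar\varphi(s),\bar\varphi(t)\}=\{a,b\}$.
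\end{proof}

For disconnected graphs we need one more lemma.

\begin{lem}\label{lem4_7}
Let $\Gamma$ be connected and not spherical. Then no non-trivial normal subgroup of $A[\Gamma]$ lies in a spherical parabolic subgroup. Moreover, $A[\Gamma]$ has trivial center and is directly indecomposable.
\end{lem}

\begin{proof}
If $N$ is a normal subgroup inside a spherical parabolic subgroup, then $\omega(\Pc(N))$ is a finite normal parabolic subgroup of $W[\Gamma]$. It is therefore trivial, and so is $N$. Let $J$ be maximal spherical. The center of $A[\Gamma]$ lies in $A_J$ by Lemma~\ref{lem3_3}\,(4), so it is trivial.

Suppose that $A[\Gamma]=N_1\times N_2$. The group $W[\Gamma]$ has trivial center and is directly indecomposable~\cite{Paris07}, so we may assume that $\omega(N_1)=1$. Being a centralizer, $A_J$ is the product of the groups $A_J\cap N_i$. So $A_J\cap N_2$ maps onto $W_J$, and $\Pc(A_J\cap N_2)=A_J$. Then $N_1$ normalizes $A_J$. Hence $N_1\le A_J$, and $N_1$ is trivial.
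\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2_3}]
Suppose that $A[\Gamma]\simeq A[\Lambda]$, and identify the two groups. Write
\[
A[\Gamma]=A_0\times A_1\times\dots\times A_k=A_0'\times A_1'\times\dots\times A_l'\,.
\]
Here $A_0$ and $A_0'$ are generated by the spherical components of $\Gamma$ and $\Lambda$, and the other factors correspond to the non-spherical components. By Lemma~\ref{lem4_7}, the center of the group is $Z(A_0)=Z(A_0')$.

Let $Q'$ be a maximal spherical $\Lambda$-parabolic subgroup. By Proposition~\ref{prop4_5}, $A_0\cap Q'$ is $\Gamma$-parabolic. It contains $Z(A_0)$, so it equals $A_0$ by Lemma~\ref{lem3_3}\,(3). The normal subgroup $A_0$ therefore projects trivially to each $A_j'$ with $j\ge1$, by Lemma~\ref{lem4_7}. So $A_0\le A_0'$, and by symmetry $A_0=A_0'$. By~\cite{Paris04}, the spherical parts of $\Gamma$ and $\Lambda$ are isomorphic.

The quotient by $A_0$ has two decompositions into directly indecomposable factors with trivial center. Each factor of one decomposition is a centralizer, so it is the product of its intersections with the factors of the other. It follows that $k=l$ and that, after renumbering, $A_i\simeq A_i'$ for all $i\ge1$. By Theorem~\ref{thm2_2} and~\cite[Theorem~1.1]{CP}, the corresponding components of $\Gamma$ and $\Lambda$ are isomorphic. The converse is clear.
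\end{proof}

\end{document}
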